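\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{remmark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Degenerate diffusion with a drift:\\ partial regularity of the free boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-12mm}

\begin{quote}
{\footnotesize {\bf Abstract:} We study the porous medium equation with a drift and a growth term, in any dimension, with no monotonicity or non-degeneracy assumption on the solution. We show that the time at which the support reaches a streamline of the drift is locally Lipschitz and semiconcave. As an application, the moving part of the free boundary is $C^{1,\alpha}$ outside a closed set of codimension at least one. In the plane it has no singular point at almost every time. The results apply to the Keller--Segel equation with degenerate diffusion.}
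\end{quote}

\section{\large Introduction}

Let $m>1$, and let $\rho_0\geq0$ be a continuous function with compact support in $\R^n$. This paper concerns the free boundary of
\begin{equation}\label{eq}
\rho_t=\Delta(\rho^m)+\nabla\cdot(\rho b)+f\rho,\qquad \rho(\cdot,0)=\rho_0 .
\end{equation}
On the drift $b(x,t)$ and the growth rate $f(x,t)$ we assume, for some $\alpha\in(0,1)$:
\begin{itemize}
\item[(A)] On bounded time intervals, $D_xb$, $f$ and $b(0,\cdot)$ are bounded and uniformly $\alpha$-H\"older continuous in all their variables.
\end{itemize}
The pressure $u=\frac m{m-1}\rho^{m-1}$ satisfies
$$
u_t=(m-1)u\Delta u+|\nabla u|^2+b\cdot\nabla u+(m-1)(\nabla\cdot b+f)u.\leqno\mbox{(PME--D)}
$$
One therefore expects the free boundary $\Gamma=\partial\{u>0\}$, with time slices $\Gamma_t=\partial\{u(\cdot,t)>0\}$, to move with outward normal velocity
\begin{equation}\label{darcy}
V=|\nabla u|+b\cdot\frac{\nabla u}{|\nabla u|}.
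\end{equation}
For $b=\nabla\Phi$ and $f=0$, Kim and Lei \cite{KL} interpreted this law in the viscosity sense. They identified the resulting solutions with the weak solutions of \cite{BH}, and proved that $\Gamma_t$ converges to equilibrium for suitable potentials. We ask where \eqref{darcy} holds in the classical sense. It cannot hold everywhere, since fronts collide and holes close, sometimes with infinite speed \cite{AG}.

When $b=0$ and $f=0$, \eqref{eq} is the Porous Medium Equation (PME); see \cite{V}. Outside the initial support its free boundary is a H\"older graph \cite{CF}. It is smooth for large times, and for short times if the data are regular and non-degenerate \cite{CVW,CW,DH,Ko,KKV}. Locally it is smooth where the solution is flat \cite{KKV}, or monotone in a cone of directions \cite{LWZ}.

With a drift much less is known. The closest work is that of Kim and Zhang \cite{KZ2}. For drifts with three spatial derivatives they show that a free boundary point either follows a streamline or advances relative to it at a H\"older rate. They obtain $C^{1,\alpha}$ regularity under cone monotonicity and a bound on $u_t$. For Hele-Shaw flows with a source or a drift see \cite{CKM,Z}. We know of no result for \eqref{eq} with a general drift that bounds the singular set of an arbitrary solution, as \cite{C,FRS1,FRS2} do for the obstacle and Stefan problems.

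To state our result, define the {\it streamline} with {\it label} $y$ by $\frac d{dt}X_t(y)=-b(X_t(y),t)$, $X_0(y)=y$. Define its {\it arrival time} $T(y)$, and the set $\OO$, by
$$
T(y):=\inf\{t:u(X_t(y),t)>0\},\qquad \OO:=\{y\notin\supp\rho_0:\ T(y)<\infty\}.
$$
The {\it moving part} of the free boundary is $\Gamma^*:=\{(x,t)\in\Gamma: x\notin X_t(\supp\rho_0)\}$. We write $D^+T$ for the superdifferential, $\dim$ for Hausdorff dimension, and $\alpha_1:=\min(\alpha/2,1/4)$.

\begin{mainthm}
Assume {\rm(A)}, and let $\rho$ be any solution of \eqref{eq}.
\begin{itemize}
\item[(a)] The set $\OO$ is open and $\Gamma^*=\{(X_{T(y)}(y),T(y)):y\in\OO\}$. Locally in $\OO$, the function $T$ is Lipschitz continuous and
$$T(y+h)+T(y-h)-2T(y)\leq C|h|^{1+\alpha_1}.$$
\item[(b)] Let $\Sigma$ be the relatively closed set of points of $\Gamma^*$ whose label satisfies $0\in D^+T(y)$. Near every point of $\Gamma^*\setminus\Sigma$, the sets $\Gamma$ and $\Gamma_t$ are $C^{1,\alpha_1}$ hypersurfaces, $u$ is $C^1$ up to $\Gamma$, $\nabla u\neq0$, and \eqref{darcy} holds.
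\item[(c)] We have $\dim\Sigma\leq n-1$. With $\Sigma_t:=\{x:(x,t)\in\Sigma\}$,
$$\dim\{t:\Sigma_t\neq\emptyset\}\leq\frac{n-1}2 .$$
In particular, if $n=2$ then $\Sigma_t$ is empty for almost every $t$. If $n\geq3$ then $\dim\Sigma_t\leq n-3$ for almost every $t$.
\end{itemize}
\end{mainthm}

\begin{remmark}
1. No regularity can be expected on $\Gamma\setminus\Gamma^*$, which is a transported piece of the initial boundary. Often this part is empty for $t>0$. By Lemma \ref{expand}, that is the case if $\{\rho_0>0\}$ is a Lipschitz domain in which $u(\cdot,0)\geq c\,\mathrm{dist}(\cdot,\Gamma_0)^\gamma$ with $\gamma<2$.

2. The bound $\dim\Sigma\leq n-1$ is attained when two concentric radial fronts collide.

3. The theorem covers the solutions of \cite{KL} for every $\Phi\in C^{2,\alpha}_{\rm loc}$, convex or not, since $\Phi$ may be modified far from the support. It also covers coefficients that depend on the solution. Examples are the Keller--Segel equation, where $b=-\nabla\phi$ and $-\Delta\phi=\rho$, and tumor growth models with $f=F(\rho)$, $F$ H\"older continuous. For bounded, compactly supported solutions of these equations, (A) holds from any positive time on, by Theorem \ref{holder} and Schauder estimates.

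4. We do not address higher regularity for smooth coefficients. For $n=3$ we do not decide whether $\Sigma_t$ is empty for almost every $t$.
\end{remmark}

For (PME), the time integral of $\rho^m$ solves the dual equation $W_t=(\Delta W)^m$ outside the initial support, and it has the same free boundary as $\rho$. A general drift destroys this structure. Under (A) we also have no Aronson--B\'enilan estimate. We therefore follow one streamline at a time, and subtract from the Newtonian potential of $\rho$ its Taylor polynomial on that streamline. The arrival time is then the blow-up time of a weighted norm of this potential, and the drift becomes a small forcing term. The main point, proved in section 2, is that a negative power of the blow-up time is a convex function of the potential, up to a small error. In section 3 we combine this with a lower bound on the Hessian of the potential to prove (a). Parts (b) and (c) are proved in section 4.

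Several tools are borrowed. Comparison of potentials goes back to \cite{P}, and the role of quadratic growth to \cite{AC,BCP}. Barriers centered at the point under study are modeled on the obstacle problem \cite{C}. Lemma \ref{harnack} follows the scheme of \cite{DiB}, and Lemma \ref{liouville} that of \cite{DS}. The passage from Lemma \ref{clean} to almost every time is the one in \cite{FRS1}.

\section{The Arrival Time}

\subsection{Definitions and Basic Properties}

By a {\it solution} we mean a continuous function $\rho\geq0$ on $\R^n\times[0,\infty)$, with $\nabla\rho^m\in L^2_{\rm loc}$ for $t>0$, that satisfies \eqref{eq} in distributions and has bounded support on bounded time intervals. We work on one such interval. There $L\geq1$ bounds $|Db|$, $|f|$ and $(m-1)|\nabla\cdot b+f|$. We put
$$
v:=\rho^m,\qquad \beta:=\frac1{m-1},\qquad q:=2+2\beta,\qquad \kappa:=2n(m-1)+4,
$$
and we let $k\geq2$ be the integer with $k<q\leq k+1$.

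The {\it frame} of a streamline $X(t)$ is the change of variables $\rho(x,t)\to\rho(X(t)+x,t)$. It preserves the form of \eqref{eq}, with the new drift $b(X(t)+x,t)-b(X(t),t)$. Thus in a frame the streamline is $x=0$ and
$$|b(x,t)|\leq L|x|.$$
The scaling $u\to H^{-1}u(rx,r^2t/H)$ also preserves the form of the equation, and multiplies $L$ by $r^2/H$.

\begin{thm}[From \cite{KZ1,HZ}]\label{holder}
Let $\rho$ be a weak solution in $B_1\times(-1,0]$ with $0\leq\rho\leq A$ and $|b|,|f|\leq A$. Then $\rho$ and $u$ are H\"older continuous in $B_{1/2}\times(-1/2,0]$, with exponent and norm depending only on $n$, $m$ and $A$.
\end{thm}

These references treat $f=0$. The general case follows by adding a variable $x_{n+1}$ and using the drift $(b,x_{n+1}f)$. We denote by $\alpha_0\in(0,\alpha]$ an exponent that serves in all our applications of the theorem. By Schauder estimates, $\rho$ is a classical solution in $\{\rho>0\}$.

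\subsection{Construction of barriers}

In the next three lemmas we work in the frame of an arbitrary streamline.

\begin{lemma}[Expansion]\label{expand}
If $u(\cdot,t_1)\geq\mu_0(R_0^2-|x|^2)_+$ with $\mu_0>0$, then $u(\cdot,t_1+t)\geq\mu(R^2-|x|^2)_+$ for $t\geq0$, where
$$
\mu=\frac{\mu_0}{1+\kappa\mu_0t},\qquad R=R_0e^{-Lt}(1+\kappa\mu_0t)^{2/\kappa}.
$$
In particular, positivity of $u$ persists along streamlines.
\end{lemma}

\begin{proof}
For $\underline u=\mu(R^2-|x|^2)$ and $|x|<R$, the right side of (PME--D) is at least
$$(L\mu-\kappa\mu^2)(R^2-|x|^2)+(4\mu^2-2L\mu)R^2.$$
Since $\mu'=-\kappa\mu^2$ and $R'=(2\mu-L)R$, the function $\underline u$ is a subsolution there.

Let $\underline\rho$ be its density and $g=(\underline\rho-\rho)_+$. In $\{|x|<R\}$, both densities are classical near any point where they agree. So Kato's inequality gives
$$g_t\leq\Delta(\underline\rho^m-\rho^m)_++\nabla\cdot(bg)+fg\quad\hbox{in }\{|x|<R\}.$$
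Test this with a cutoff that varies in a layer of width $\e$ at $|x|=R$. In the layer, $g=O(\e^\beta)$ and $(\underline\rho^m-\rho^m)_+=O(\e^{1+\beta})$, so the errors are $O(\e^\beta)$. Gronwall's lemma gives $g=0$.
\end{proof}

\begin{lemma}[Finite Propagation]\label{finite}
Suppose that $u(\cdot,t_1)$ vanishes in $B_d$ and that $u(\cdot,t_1)\leq K|x|^2$ with $K\geq L$. Then $u(\cdot,t_1+t)$ vanishes in $B_{d/4}$ for $0\leq t\leq1/(16\kappa K)$.
\end{lemma}

\begin{proof}
Let $r=\frac d2e^{-Lt}$, $A=4K/(1-8\kappa Kt)$ and $\bar u=A\,((|x|-r)_+^2+\e)$. Then $\bar u>u$ initially. At a first contact point $u$ is positive, hence classical, and $\Delta u\leq2nA$. The equation then gives
$$u_t\leq(\kappa A+3L)\bar u+2ALr(|x|-r)_+<\bar u_t,$$
because $A'=2\kappa A^2$ and $r'=-Lr$. So there is no contact, and we let $\e\to0$.
\end{proof}

\begin{lemma}[Harnack Inequality]\label{harnack}
There is $C_*=C_*(n,m)$ such that, if $u(0,t_0)=0$ and $0<s\leq\min(\frac1{2L},\frac{t_0}2)$, then $u(x,t_0-s)\leq C_*|x|^2/s$ for all $x$.
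\end{lemma}

\begin{proof}
Suppose that $H:=u(x_1,t_0-s)>C_*|x_1|^2/s$. Shift time and rescale with $r^2=Hs/C_*$. Then $u(x_1,0)=1$, $|x_1|\leq1$, $u(0,C_*)=0$, and $L\leq1/(2C_*)$.

Let $Q_\sigma=\bar B_\sigma(x_1)\times[-\sigma^2,0]$. Let $\sigma_0\in[0,1)$ maximize $(1-\sigma)^{\kappa/2}\max_{Q_\sigma}u$, and let $H_2=u(x_2,t_2)=\max_{Q_{\sigma_0}}u$. With $\ell=(1-\sigma_0)/2$ we have
$$H_2\geq(2\ell)^{-\kappa/2}\geq1,\qquad u\leq2^{\kappa/2}H_2\quad\hbox{in }B_\ell(x_2)\times[t_2-\ell^2,t_2].$$
Theorem \ref{holder}, rescaled by $\ell$ and $H_2$, gives $u(\cdot,t_2)\geq H_2/2$ in $B_{c\ell}(x_2)$.

Apply Lemma \ref{expand} along the streamline through $(x_2,t_2)$. At time $C_*$, $u$ is positive in a ball whose radius is at least $c\,\ell\,(H_2\ell^{-2}C_*)^{2/\kappa}\geq cC_*^{2/\kappa}$, and whose center lies in $B_6$. For large $C_*$ this contradicts $u(0,C_*)=0$.
\end{proof}

From now on, unless otherwise stated, labels range over a compact subset of $\OO$. Constants and smallness conditions may depend on this set, on the coefficients and on the solution, but not on the label. For a given label $y$ we write $s=T(y)-t$ for the {\it remaining time}. We write $d(s)$ for the distance from $X_t(y)$ to $\supp\rho(\cdot,t)$.

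\begin{prop}\label{basic}
The function $T:\R^n\setminus\supp\rho_0\to(0,\infty]$ is continuous. The point $X_t(y)$ lies outside the support for $t<T(y)$, and on $\Gamma_t$ for $t=T(y)$. In the frame of $y\in\OO$, for small $s>0$ and at time $t=T(y)-s$,
\begin{gather}
u\leq C_*|x|^2/s,\qquad R^{\alpha_0}[\rho]_{C^{\alpha_0}(B_{2R})}\leq C(R^2/s)^\beta\quad\hbox{for all }R>0,\label{upper}\\
u\geq c|x_1|^2/s\ \hbox{ in }B_{c|x_1|}(x_1),\ \hbox{ for some }x_1\neq0,\label{lower}\\
cs^{C}\leq d(s)\leq Cs^{1/(2-\alpha_0)}.\label{hole}
\end{gather}
The constant in \eqref{lower} depends only on $n$ and $m$.
\end{prop}

\begin{proof}
Let $T^-\leq T$ be the supremum of the times at which the streamline is outside the support. By Lemmas \ref{expand} and \ref{finite}, $T^->0$, and the streamline is outside the support exactly for $t<T^-$.

Suppose $T^-<\infty$. Lemma \ref{finite} shows that, for $t$ slightly less than $T^-$,
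\begin{equation}\label{blow}
\sup_x\frac{u(x,t)}{|x|^2}\geq\frac1{16\kappa(T^--t)}.
\end{equation}
If $T>T^-$, Lemma \ref{harnack} would bound the left side as $t\uparrow T^-$. Hence $T=T^-$. It follows that $\{T>t\}$ and $\{T<t\}$ are both open, so $T$ is continuous.

The first bound in \eqref{upper} is Lemma \ref{harnack}. It allows us to apply Theorem \ref{holder} in $B_{4R}\times(t-s,t]$ after rescaling, which gives the second. The same estimate for $u$, together with \eqref{blow}, gives \eqref{lower}.

By Lemma \ref{finite} and \eqref{upper}, $d(s')\geq d(s)/4$ for $(1-c)s\leq s'\leq s$. Iterating from a fixed small $s$ gives the lower bound in \eqref{hole}. For the upper bound, note that $c|x_1|^2/s\leq u(x_1,t)\leq C|x_1|^{\alpha_0}$ and $d(s)\leq|x_1|$.
\end{proof}

In particular $\OO$ is open, and $\Gamma^*$ is the graph described in part (a).

\subsection{Normalized Potentials}

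Let $N$ be the fundamental solution, $\Delta N=\delta_0$. Let $g$ have compact support not containing the origin. We denote by $\G_jg$ the potential $N*g$ minus its Taylor polynomial of degree $j$ at the origin. Thus $\Delta\G_jg=g$, and $\G_j\Delta g=g$.

Suppose that $g_0,g_1$ are supported in $\{R/2\leq|x|\leq2R\}$, and that $|g_0|+R^{-1}|g_1|\leq A$. Then
\begin{equation}\label{pot}
R^{-2}|\G_k(g_0+\nabla\cdot g_1)|+R^{-1}|\nabla\G_{k+1}g_0|\leq CA(|x|/R)^q .
\end{equation}
If also $R^{\alpha_0}[g_0]_{C^{\alpha_0}}\leq A$, then $|D^2\G_{k+2}g_0|$ obeys the same bound. Indeed, for $R=1$ each of these functions is $O(A|x|^{k+1})$ for $|x|\leq1/4$, and $O(A|x|^k)$ elsewhere. We will apply these bounds to $\rho_R=\chi_R\rho$, where $\chi_R$, $R\in2^{\mathbb Z}$, is a smooth dyadic partition of unity subordinate to the annuli above.

For a point $\xi$ outside the support at time $t$, the {\it normalized potential} is
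$$W_\xi(x):=\G_k[\rho(\xi+\cdot,t)](x).$$
Differentiation with respect to the center gives
\begin{equation}\label{center}
\nabla_\xi W_\xi=\nabla\G_{k+1}[\rho(\xi+\cdot,t)],\qquad D^2_\xi W_\xi=D^2\G_{k+2}[\rho(\xi+\cdot,t)].
\end{equation}

\begin{lemma}\label{dual}
Let $W(\cdot,t)=W_{X_t(y)}$ for $0<t<T(y)$. Then $W$ is $C^2$ in $x$ and $C^1$ in $t$. There is $c_0=c_0(n,m)>0$ such that, for small $s=T(y)-t$,
$$
|W_t-(\Delta W)^m|\leq Cs^{-\beta}\log(1/s)\,|x|^q,\qquad\sup_x\frac{W}{|x|^q}\geq c_0s^{-\beta}.
$$
\end{lemma}

\begin{proof}
In the frame of $y$ we have $W=\G_k\rho$, and $v$ vanishes near the origin. Hence
$$W_t=v+\G_k(\nabla\cdot(b\rho)+f\rho).$$
The right side is continuous, and $v=(\Delta W)^m$. By \eqref{upper} and \eqref{pot}, each $\rho_R$ contributes at most $Cs^{-\beta}|x|^q$ to the last term. By \eqref{hole}, at most $C\log(1/s)$ of the $\rho_R$ are nonzero.

For the second bound, note that $W(0,t)=0$ and $\Delta W=\rho\geq0$. By \eqref{lower} and Green's formula, the mean of $W$ over the sphere $|x|=2|x_1|$ is at least $c|x_1|^2(|x_1|^2/s)^\beta$.
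\end{proof}

\subsection{Comparison Principle for Arrival Times}

The next theorem is the main tool of the paper. It uses only the convexity and homogeneity of the dual equation.

\begin{thm}[Comparison Principle]\label{cp}
There are $\eta_0,C>0$, depending on $n$, $m$ and $c_0$, with the following property. Let $0<\eta\leq\eta_0$ and $\lambda_1,\dots,\lambda_J\geq0$. For $0\leq i\leq J$, let $W_i$ be a function on $\R^n\times[0,\tau_i)$, $C^2$ in $x$ and $C^1$ in $t$, with $\Delta W_i\geq0$. Assume:
\begin{itemize}
\item[(i)] $|\partial_tW_i-(\Delta W_i)^m|\leq\eta(\tau_i-t)^{-1-\beta}|x|^q$;
\item[(ii)] $W_i=O(\min(|x|^k,|x|^{k+1}))$, locally uniformly in $t\in[0,\tau_i)$;
\item[(iii)] $\sup_xW_0/|x|^q\geq c_0(\tau_0-t)^{-\beta}$ for $t$ near $\tau_0$;
\item[(iv)] $W_0\leq\sum_{i\geq1}\lambda_iW_i+\eta\tau_0^{-\beta}|x|^q$ at $t=0$.
\end{itemize}
Then
$$(1-C\eta)\,\tau_0^{-\beta}\leq\sum_{i\geq1}\lambda_i\tau_i^{-\beta}.$$
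\end{thm}

\begin{proof}
1. Write $\Delta|x|^q=C_1|x|^{q-2}$, and set $A=(1+4/\beta)\eta$ and $\sigma=(2C_1^m/\beta)^\beta A$. We take $\eta_0$ so small that $A<c_0$ and $\sigma<1$. Suppose that $\sum\lambda_i\tau_i^{-\beta}<(1-\sigma)\tau_0^{-\beta}$. Then we can choose $0<\theta_i<\tau_i/\tau_0$ with $\sum\lambda_i\theta_i^{-\beta}\leq1-\sigma$. For $0\leq t<\tau_0$ put
$$
\Psi:=\sum_{i\geq1}\lambda_iW_i(x,\theta_it)+A(\tau_0-t)^{-\beta}|x|^q,\qquad E:=(\tau_0-t)^{-1-\beta}|x|^q .
$$

2. Apply Jensen's inequality with the weights $\lambda_i\theta_i^{-\beta}$ and $\sigma$. Since $(q-2)m=q$ and $\beta m=1+\beta$, it gives
$$
(\Delta\Psi)^m\leq\sum\lambda_i\theta_i(\Delta W_i)^m+\sigma^{1-m}(C_1A)^mE=\sum\lambda_i\theta_i(\Delta W_i)^m+\tfrac12\beta AE .
$$
On the other hand, $\tau_i-\theta_it\geq\theta_i(\tau_0-t)$. So (i) yields
$$
\Psi_t\geq\sum\lambda_i\theta_i(\Delta W_i)^m-\eta E\sum\lambda_i\theta_i^{-\beta}+\beta AE .
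$$
Therefore $\Psi_t-(\Delta\Psi)^m\geq\eta E\geq\partial_tW_0-(\Delta W_0)^m$.

3. By (iv) and (ii), the function $W_0-\Psi-\e(1+t)$ is negative at $t=0$ and for large $|x|$. At a first zero we would have $0\leq\Delta W_0\leq\Delta\Psi$ and $\partial_tW_0\geq\Psi_t+\e$, contrary to step 2. Hence $W_0\leq\Psi$. Since $\theta_i\tau_0<\tau_i$, (ii) now gives
$$\sup_xW_0/|x|^q\leq C'+A(\tau_0-t)^{-\beta}$$
with $C'$ independent of $t$. This contradicts (iii), because $A<c_0$.
\end{proof}

At a fixed time $t_1$, let $\tau(\xi)$ be the remaining time of the streamline through $(\xi,t_1)$. Let $\bar\rho$ be the solution of (PME) that agrees with $\rho$ at time $t_1$. Let $t_1+\bar\tau(\xi)$ be its arrival time at the fixed point $\xi$.

\begin{cor}\label{cmp}
Let $s$ and $\eta$ be small, and let $0<\tau(\xi_i)\leq s$ for $0\leq i\leq J$. Suppose that $W_{\xi_0}\leq\sum_{i\geq1}\lambda_iW_{\xi_i}+\eta\,\tau(\xi_0)^{-\beta}|x|^q$ at time $t_1$. Then
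\begin{equation}\label{convex}
\big(1-C\eta-Cs\log(1/s)\big)\,\tau(\xi_0)^{-\beta}\leq\sum_{i\geq1}\lambda_i\tau(\xi_i)^{-\beta}.
\end{equation}
Moreover, if $0<\tau(\xi)\leq s$, then
\begin{equation}\label{free}
|\bar\tau(\xi)-\tau(\xi)|\leq Cs^2\log(1/s).
\end{equation}
\end{cor}

\begin{proof}
By Lemma \ref{dual}, the potentials along the streamlines satisfy (ii) and (iii). They satisfy (i) with $\eta$ replaced by $Cs\log(1/s)$. This gives \eqref{convex}.

The potential of $\bar\rho$ centered at $\xi$ solves the dual equation exactly. It satisfies (iii) at its own arrival time, if that is finite, and at time $t_1$ it equals $W_\xi$. Apply Theorem \ref{cp} with $J=1$ and $\lambda_1=1$, taking for $W_0$ the potential with the earlier arrival. If $\bar\tau>2\tau$, replace $\bar\tau$ by $2\tau$. This gives \eqref{free}.
\end{proof}

\section{Semiconcavity of the Arrival Time}

We will estimate the dependence of $W_\xi$ on $\xi$, to first and then to second order, and insert the result in \eqref{convex}.

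\subsection{A first estimate}

\begin{lemma}\label{almost}
For every $\delta>0$ we have $d(s)\geq cs^{1+\delta}$ for small $s$, and locally $|T(y)-T(y')|\leq C|y-y'|^{1-\delta}$.
\end{lemma}

\begin{proof}
Let $t_1=T(y)-s$, $\xi_1=X_{t_1}(y)$ and $d=d(s)$. Suppose $|\xi-\xi_1|\leq d/2$. Then $\rho(\xi+x,t_1)$ vanishes for $|x|<d/2$, and by \eqref{upper} it is at most $C(|x|^2/s)^\beta$. Summing \eqref{pot} over $R\geq d/4$ and using \eqref{center}, we find
$$|\nabla_\xi W_\xi|\leq Cs^{-\beta}d^{-1}|x|^q.$$
We now apply \eqref{convex} with $J=1$ and $\xi_0=\xi$, unless $\tau(\xi)\geq s$. In either case,
$$
\tau(\xi)\geq s-Cs\Big(\frac{|\xi-\xi_1|}d+s\log\frac1s\Big)\qquad\hbox{for }|\xi-\xi_1|\leq cd .
$$
Let $s^{3/2}\leq s'\leq s$. The streamlines that start within distance $cds'/s$ of $\xi_1$ are then still outside the support at time $T(y)-s'$. Hence
$$d(s')/s'\geq c\,d(s)/s.$$
Starting from a fixed small value, we reach any $s$ in $O(\log\log(1/s))$ such steps. So $d(s)\geq cs(\log\frac1s)^{-C}$, which proves the first claim.

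If $T(y)-T(y')=s>0$, then the streamline of $y'$ is in the support at time $T(y)-s$. So $d(s)\leq C|y-y'|$, and the second claim follows.
\end{proof}

\subsection{The Hessian of the potential}

The bounds \eqref{pot} give only $|D^2_\xi W_\xi|\leq Cs^{-\beta}d^{-2}|x|^q$, which is about $s^{-2-\beta}|x|^q$. The equation improves the bound from below by almost a full power of $s$.

\begin{lemma}\label{hessian}
Let $\delta>0$. If $\xi$ has small remaining time $s>0$, then for every unit vector $e$,
$$
e\cdot D^2_\xi W_\xi(x)\,e\geq-Cs^{-1-\beta-\delta}|x|^q\qquad\hbox{for all }x\in\R^n .
$$
\end{lemma}

\begin{proof}
We work in the frame of the streamline through $\xi$, and let $s$ be the remaining time at the variable time $t$. Set $U=\G_{k+2}\rho$ and $z=-U_{ee}$. By \eqref{center} we must bound $z$ from above. The function $z$ is continuous. It is $O(|x|^k)$ at infinity, and $|z|\leq Cs^{-\beta}d^{-2}|x|^q$.

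\medskip
1. [The forcing term] Let $Y(t)$ be any streamline in this frame, so that $\dot Y=-b(Y,t)$. For $h>0$ let $\delta_h^2\varphi=h^{-2}[\varphi(Y+he)+\varphi(Y-he)-2\varphi(Y)]$. As in Lemma \ref{dual},
\begin{equation}\label{ode}
\frac d{dt}\delta_h^2U=\delta_h^2v+\delta_h^2F,\qquad F:=\G_{k+2}(\nabla\cdot(b\rho)+f\rho)-b(Y,t)\cdot\nabla\G_{k+2}\rho .
\end{equation}
We claim that, for $h\leq d/16$,
\begin{equation}\label{force}
|\delta_h^2F|\leq Cs^{-\beta}d^{-2}(|Y|+h)^q .
\end{equation}
Let $F_R$ be the contribution of $\rho_R$; only bounded $R\geq d/2$ occur. It suffices to show that $|\delta_h^2F_R|\leq CA((|Y|+h)/R)^q$, where $A=(R^2/s)^\beta$, and then to sum over $R$.

Dilate space so that $R=1$, replacing $b$ by $b(R\,\cdot)/R$. Then $|b|\leq L|x|$, the $C^{\alpha_0}$ norms of $Db$ and $f$ are bounded, and $\|\rho_1\|_{C^{\alpha_0}}\leq CA$ by \eqref{upper}. If $|Y|\leq1/4$, both potentials in $F_1$ are harmonic in $B_{1/2}$ and vanish to order $k+3$ at the origin. Hence $|\delta_h^2F_1|\leq CA(|Y|+h)^{k+1}$.

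If $|Y|\geq1/4$, the Taylor polynomials contribute at most $CA|Y|^k$. What remains of $F_1$ is
$$
N*\big[\nabla\cdot\big((b-b(Y))\rho_1\big)\big]+N*(f\rho_1).
$$
The second term has Hessian $O(A)$ by Schauder's estimate. So does the first near $Y$ when $|Y|\geq4$. For $|Y|\leq4$, take a smooth cutoff $\chi$ equal to $1$ on $B_8$, and write
$$
(b(x)-b(Y))\rho_1(x)=\rho_1(Y)\chi(x)Db(Y)(x-Y)+g(x),\qquad|g(x)|\leq CA|x-Y|^{1+\alpha_0}.
$$
The first summand is smooth, and $g$ has bounded support. The second difference of $\nabla N*g$ at $Y$ is bounded by
$$
CA\int_{|x|\leq3h}h^{-2}|x|^{1-n}h^{1+\alpha_0}\,dx+CA\int_{2h\leq|x|\leq C}|x|^{-1-n}|x|^{1+\alpha_0}\,dx\leq CA .
$$
This proves \eqref{force}.

\medskip
2. [A differential inequality] Let $a=m\rho^{m-1}$ and $D_t=\partial_t-b\cdot\nabla$. Where $\rho>0$, the function $z$ is $C^2$ in $x$, and by convexity $-v_{ee}\leq-a\rho_{ee}=a\Delta z$. Where $v(Y)=0$ we have $-\delta_h^2v\leq0$. Integrate \eqref{ode} in time, let $h\to0$, and use Lemma \ref{almost}. We obtain
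\begin{equation}\label{sub}
D_tz\leq a\Delta z+C_2s^{-2-\beta-\delta}|x|^q .
\end{equation}
This holds in integrated form along every arc of a streamline on which $\rho>0$. It also holds along every arc on which $\rho=0$, with the term $a\Delta z$ omitted.

\medskip
3. [The barrier] Where $\rho>0$ we have $D_tv-a\Delta v\geq-C_3v$. Since $a=mv^{1/(1+\beta)}$, Young's inequality gives, for every $s>0$,
\begin{equation}\label{young}
a\Delta|x|^q\leq\beta s^{-1}|x|^q+C_4s^\beta v .
\end{equation}
Put
$$G=\Lambda s^{-\delta}\big(Kv+s^{-1-\beta}|x|^q\big),\qquad K=2C_4/\delta.$$
Fix a small $s_1$ with $C_3s_1\leq\delta/2$ and $qLs_1\leq1/2$. For $s\leq s_1$,
$$
D_tG-a\Delta G\geq\Lambda s^{-\delta}\Big[\Big(\frac{K\delta-C_4}s-KC_3\Big)v+\Big(\frac1s-qL\Big)s^{-1-\beta}|x|^q\Big]\geq\frac\Lambda2s^{-2-\beta-\delta}|x|^q .
$$
The same holds, with $v=a=0$, along arcs on which $\rho=0$. Choose $\Lambda\geq2C_2$ so large that $z\leq G$ at $s=s_1$.

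The function $z-G-\e(1+t)$ is negative initially and for large $|x|$. Suppose it has a first zero. If $\rho>0$ there, then $\Delta z\leq\Delta G$ at that point, and \eqref{sub} gives a contradiction along the backward streamline. If $\rho=0$ there, then $\rho=0$ on the whole backward streamline by Lemma \ref{expand}, and \eqref{sub} again gives a contradiction. Hence $z\leq G$. Finally, $v\leq Cs^{-1-\beta}|x|^q$ by \eqref{upper}.
\end{proof}

\subsection{Approximate concavity}

For $P=(x_P,t_P)\in\Gamma^*$ let $T_P:=T\circ X_{t_P}^{-1}$. This is the arrival time when streamlines are labeled by their position at time $t_P$. In particular $T_P(x_P)=t_P$.

\begin{prop}\label{concave}
Let $0<\delta\leq1/10$, let $r$ be small, and let $r^{1-\delta}\leq s\leq r^{1/2}$. Let $\bar x=\sum\lambda_ix_i$ be a convex combination of points of $\bar B_r(x_P)$, and let $\Theta=\max_{i,j}|T_P(x_i)-T_P(x_j)|$. Then
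$$
T_P(\bar x)\geq\sum\lambda_iT_P(x_i)-C\big(\Theta^2/s+s^{2-\delta}\big).
$$
\end{prop}

\begin{proof}
Let $t_1=t_P-s$ and $\phi=X_{t_1}\circ X_{t_P}^{-1}$, so that $|D\phi-I|\leq Cs$. Put $\xi_i=\phi(x_i)$ and $\xi_0=\sum\lambda_i\xi_i$. By Lemma \ref{almost}, $s/2\leq\tau\leq2s$ in $B_{2r}(\phi(x_P))$. So Lemma \ref{hessian} applies throughout this ball, and
$$
W_{\xi_0}\leq\sum\lambda_iW_{\xi_i}+Cr^2s^{-1-\beta-\delta}|x|^q .
$$
Since $r\leq s$, we may use \eqref{convex} with $\eta=Cs^{1-\delta}$. With $\hat\tau=\sum\lambda_i\tau(\xi_i)$, Taylor's formula gives
$$
(1-Cs^{1-\delta})\,\tau(\xi_0)^{-\beta}\leq\sum\lambda_i\tau(\xi_i)^{-\beta}\leq(1+C\Theta^2/s^2)\,\hat\tau^{-\beta}.
$$
Hence $\tau(\xi_0)\geq\hat\tau-C(\Theta^2/s+s^{2-\delta})$. Finally $|\xi_0-\phi(\bar x)|\leq Csr\leq Cs^2$. By Lemma \ref{almost}, replacing $\xi_0$ by $\phi(\bar x)$ changes $\tau$ by at most $Cs^{2-\delta}$.
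\end{proof}

\begin{proof}[Proof of the Main Theorem, part (a)]
Let $P$ have label $y$. Apply Proposition \ref{concave} to the two points $X_{t_P}(y\pm h)$, with $r=C|h|$ and $s=r^{2/3}$. Since $\Theta\leq Cr^{1-\delta}$, the error is at most $C|h|^{4/3-2\delta}$. The flow is $C^{1,\alpha}$, so the midpoint of the two points lies within $C|h|^{1+\alpha}$ of $x_P$. By Lemma \ref{almost} this costs a further $C|h|^{(1+\alpha)(1-\delta)}$. For small $\delta$ we obtain the inequality in (a).

A continuous function satisfying this inequality is locally semiconcave with modulus $Cr^{\alpha_1}$. It is therefore locally Lipschitz \cite[Section 2.1]{CS}.
\end{proof}

We will also use that the sets $D^+T(y)$ are nonempty, compact and convex, and upper semicontinuous in $y$ \cite[Chapter 3]{CS}. In particular $\Sigma$ is closed in $\Gamma^*$.

\section{Regularity of the Free Boundary}

\subsection{Regular points}

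Fix $P_0\in\Gamma^*\setminus\Sigma$. We first show that the pressure grows linearly near $P_0$, and then classify the blow-up limits.

\begin{lemma}\label{linear}
There is a unit vector $e$ such that $\partial_eT_P\geq c$ a.e.\ in $B_c(x_P)$, for all $P\in\Gamma^*$ near $P_0$. In the frame of $P$, for all $x$ and for small $|t|$ and $s>0$,
$$
u(x,t_P+t)\leq C(|x|+|t|),\qquad u(0,t_P+s)\geq cs .
$$
\end{lemma}

\begin{proof}
For the first claim, separate $0$ from the superdifferential at $P_0$ by a hyperplane, and use upper semicontinuity.

Let $\lambda=|x|+|t|$ be small; otherwise the upper bound holds because $u$ is bounded. The streamline through $(x_P+C\lambda e,t_P)$ has arrival time at least $t_P+2\lambda$. At time $t_P+t$ it is within distance $C\lambda$ of the origin of the frame. Lemma \ref{harnack} along this streamline gives $u(x,t_P+t)\leq C\lambda$.

For the lower bound, take $x_1$ from \eqref{lower} at time $t_P-s$. We have $|x_1|\geq d(s)\geq cs$, because $T$ is Lipschitz. The upper bound just proved gives $|x_1|\leq Cs$. Thus $u(\cdot,t_P-s)\geq cs$ on a ball of radius $cs$ contained in $B_{Cs}$. Lemma \ref{expand} then gives $u(0,t_P+C's)\geq c's$ for a large fixed $C'$.
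\end{proof}

\begin{lemma}[Liouville Theorem]\label{liouville}
Let $u$ be the pressure of a solution of {\rm(PME)} in $\R^n\times\R$ with
$$c(t-S(x))_+\leq u\leq C(t-S(x))_+.$$
Assume $S(0)=0$, $|\nabla S|\leq C$ and $\partial_eS\geq c$ for some unit vector $e$. Then $S(x)=p\cdot x$ and $u=|p|^{-2}(t-p\cdot x)_+$ for some $p\neq0$.
\end{lemma}

\begin{proof}
1. Rescaled interior estimates give $|\nabla v|\leq C(t-S)_+^\beta$. So $w=\int_{-\infty}^tv$ satisfies $|\nabla w|\leq Cv$, $\Delta w=\rho$ and $w_t=v$. The functions $\partial_jw$ and $v$ are continuous, vanish where $u=0$, and solve $z_t=a\Delta z$ in $\{u>0\}$.

Fix $j$, and let $\sigma_-$ and $\sigma_+$ be the infimum and supremum of $\partial_jw/v$ over $\{u>0\}$. Suppose that $\sigma_-<\sigma_+$. Then
$$z_-=\partial_jw-\sigma_-v\qquad\hbox{and}\qquad z_+=\sigma_+v-\partial_jw$$
are nonnegative solutions with sum $(\sigma_+-\sigma_-)v$.

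\medskip
2. Choose $x_*=-Ce$ with $S(x_*)\leq-3$. One of $z_\pm$, call it $z$, is at least $\frac12(\sigma_+-\sigma_-)v$ at $(x_*,-2)$. Let $\delta$ be small and $R$ large. Since $\partial_eS\geq c$, every $x\in B_R$ with $S(x)\leq-1-\delta$ is joined to $x_*$ by a path of length at most $CR$ inside $\{S\leq-1-\delta\}$. Wait at $x_*$ until time $-1-\delta/2$, and then follow this path until time $-1$. Harnack's inequality along the resulting curve gives
$$z(x,-1)\geq c_1v(x,-1)\qquad\hbox{for such }x,$$
where $c_1=c(\delta,R)(\sigma_+-\sigma_-)>0$.

\medskip
3. Choose $c_2>0$ such that $u(\cdot,-1)=0$ in $B_{2c_2}$, and let $x_0\in B_{c_2}$. At time $-1$, the function $\tilde z=c_1v-z$ is at most $c_1v$. It is positive only where $0<v\leq C\delta^{1+\beta}$ or $|x|\geq R$. Hence
$$
\tilde z(x,-1)\leq c_1\e|x-x_0|^q,\qquad\e=C(\delta^{1+\beta}+R^{-1-\beta}).
$$
By \eqref{young}, $G=e^{K(t+1)}(v+|x-x_0|^q)$ is a supersolution in $\{u>0\}$ for some $K=K(n,m)$. Moreover $\tilde z$ vanishes where $u=0$ and is $o(|x|^q)$ at infinity. The maximum principle gives $\tilde z\leq c_1\e G$ for $t\geq-1$.

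Fix $\delta$ and $R$ so that $\e e^{2K}\leq1/2$, and evaluate at $x=x_0$. We obtain $z\geq\frac12c_1v$ in $B_{c_2}\times[-1,1]$.

\medskip
4. The hypotheses and the numbers $\sigma_\pm$ are invariant under $u\to\lambda^{-1}u(\lambda x,\lambda t)$. Letting $\lambda\to\infty$ along a sequence, we find that one of $z_\pm$ is at least $\frac12c_1v$ everywhere. This contradicts the definition of $\sigma_\pm$.

Hence $\nabla w=-pw_t$ for a constant vector $p$. So $w$ is a function of $t-p\cdot x$, $S=p\cdot x$, and $p\neq0$. The identity $\Delta w=\rho$ becomes $|p|^2u_t=1$ in $\{u>0\}$.
\end{proof}

We need two known facts about (PME). The first is that solutions whose pressure grows at most linearly in $x$ are determined by their initial data \cite{BCP}. The second is the following consequence of \cite[Theorem 1]{KKV}.

\begin{thm}[From \cite{KKV}]\label{kkv}
There is $\delta_0(n,m)>0$ with the following property. If the pressure of a solution of {\rm(PME)} in $B_1\times(-1,0]$ lies between $(x_n+t-\delta_0)_+$ and $(x_n+t+\delta_0)_+$, then its free boundary in $B_{1/2}\times(-1/2,0]$ is a graph $t=\bar T(x)$ with $|D^2\bar T|\leq C(n,m)$.
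\end{thm}

\begin{proof}[Proof of the Main Theorem, part (b)]
1. [Blow-up] Let $P_j\in\Gamma^*$ tend to $P_0$, and let $s_j\downarrow0$. In the frame of $P_j$ set
$$u_j(x,t)=s_j^{-1}u(s_jx,t_{P_j}+s_jt),\qquad S_j(x)=s_j^{-1}\big(T_{P_j}(x_{P_j}+s_jx)-t_{P_j}\big).$$
The rescaled drift and growth rate tend to zero locally uniformly. By Lemma \ref{linear} and Theorem \ref{holder}, a subsequence of $(u_j,S_j)$ converges locally uniformly to a pair $(u_\infty,S)$. Lemma \ref{linear}, applied at all nearby free boundary points, shows that this pair satisfies the hypotheses of Lemma \ref{liouville}. Hence
$$u_\infty=|p|^{-2}(t-p\cdot x)_+,\qquad S=p\cdot x,\qquad c\leq|p|\leq C.$$

2. [Removing the drift] Let $\bar u_j$ solve (PME) for $t\geq-1$ with initial pressure $u_j(\cdot,-1)\leq C(1+|x|)$. These solutions lie below the supersolution $C(\sqrt{\mu^2+|x|^2}+\mu)$, where $\mu=1+C'(t+1)$. By compactness and uniqueness, $\bar u_j\to u_\infty$ locally uniformly for $t>-1$.

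By \eqref{free}, the arrival times of $\bar u_j$ converge to $p\cdot x$ locally uniformly in $\{p\cdot x>-1\}$. Together, these two facts show that $\bar u_j$ lies between arbitrarily close translates of $u_\infty$ on compact subsets of $\{t>-1\}$. So Theorem \ref{kkv} applies to $\bar u_j$ for large $j$, after a rotation and a scaling, in a cylinder whose inner half contains a fixed neighborhood of the origin.

The sequences were arbitrary. We conclude that, for all $P\in\Gamma^*$ near $P_0$ and all small $s$, the function $\bar\tau$ defined at time $t_1=t_P-s$ satisfies
$$|D^2\bar\tau|\leq C/s\qquad\hbox{in }B_{cs}(X_{t_1}(y)),$$
where $y$ is the label of $P$.

\medskip
3. [Conclusion] Combine this with \eqref{free}, the Lipschitz continuity of $T$ and the $C^{1,\alpha}$ regularity of the flow. For $|h|\leq cs$ we get
$$
|T(y+h)+T(y-h)-2T(y)|\leq C\big(|h|^2/s+s^2\log(1/s)+|h|^{1+\alpha}\big).
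$$
The choice $s=|h|^{2/3}$ shows that $T$ is $C^{1,\alpha_1}$ near the label of $P_0$. Its gradient does not vanish there, so $\Gamma$ and $\Gamma_t$ are $C^{1,\alpha_1}$ hypersurfaces near $P_0$.

It follows that $p=\nabla T_{P_0}(x_{P_0})$ in step 1. Given points of $\{u>0\}$ tending to $P_0$, let $P_j$ be the free boundary points on their streamlines, and let $s_j$ be the times elapsed since $P_j$. Interior Schauder estimates for $u_j$ near $(0,1)$ show that, at the given points,
$$\nabla u\to-p/|p|^2,\qquad u_t-b\cdot\nabla u\to|p|^{-2}.$$
Thus $u$ is $C^1$ up to $\Gamma$, with $\nabla u\neq0$. The outward normal at $P_0$ is $p/|p|$, and the normal velocity relative to the streamlines is $1/|p|=|\nabla u|$. This is \eqref{darcy}.
\end{proof}

\subsection{Singular points}

At a singular point the exponent in part (a) improves to almost $2$.

\begin{lemma}\label{clean}
Let $1<\gamma<2$ and $P\in\Sigma$. Then $T_P(x_P+x)\leq t_P+C|x|^\gamma$ for small $|x|$. Consequently, nearby singular labels satisfy $|T(y)-T(y')|\leq C|y-y'|^\gamma$.
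\end{lemma}

\begin{proof}
We may assume $\gamma=2-3\delta$ with $\delta\leq1/10$. Let $\vartheta(x)=T_P(x_P+x)-t_P$, so that $|\vartheta(x)|\leq C|x|$. Apply Proposition \ref{concave} to the points $x_P$ and $x_P+x$, with $r=|x|$, $\Theta=|\vartheta(x)|$ and $s=\max(r^{1-\delta},\Theta^{2/3})$. The error is at most $C(\Theta^{5/4}+r^\gamma)$, so
$$
\vartheta(x/2)\geq\tfrac12\vartheta(x)-C|x|^{1/4}|\vartheta(x)|-C|x|^\gamma .
$$
Set $a_j=2^j\vartheta(2^{-j}x)$. As long as $a_j>0$, this gives
$$
a_{j+1}\geq(1-C2^{-j/4}r^{1/4})\,a_j-C2^{-j(\gamma-1)}r^\gamma .
$$
For small $r$ the product of the factors in parentheses is at least $1/2$. So if $a_0>C'r^\gamma$ with $C'$ large, then $\inf_ja_j>0$. This is impossible, because $0\in D^+\vartheta(0)$ means that $\limsup_{x\to0}\vartheta(x)/|x|\leq0$.
\end{proof}

Let $Z$ be the set of singular labels in a fixed compact subset of $\OO$.

\begin{lemma}\label{flat}
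There is $\e>0$ such that, for $y\in Z$ and small $r$, the set $Z\cap B_r(y)$ can be covered by $Cr^{-\e(n-1)}$ balls of radius $r^{1+\e}$ centered in $Z$.
\end{lemma}

\begin{proof}
Fix $\gamma=2-3\delta>2-\alpha_0$, with $\delta\leq1/10$. Let $P$ have label $y$, and let $K$ be the convex hull of $X_{t_P}(Z\cap B_r(y))$. By Lemma \ref{clean}, $T_P\leq t_P+Cr^\gamma$ on $K$, and $T_P\geq t_P-Cr^\gamma$ at the points that generate $K$. Proposition \ref{concave}, with $s$ comparable to $r^{1-\delta}$, extends the lower bound to all of $K$.

Suppose that $K$ contains a ball $B_\ell(\xi)$. Then the streamline through $(\xi,t_P)$ has $d(s)\geq\ell/2$ for $s=C'r^\gamma$. By \eqref{hole}, $\ell\leq Cr^{1+\e}$, where $1+\e=\gamma/(2-\alpha_0)$.

A bounded convex set with inradius $\ell$ lies in a slab of width $C(n)\ell$. Hence $K$ lies in a slab of width $Cr^{1+\e}$, and it has diameter at most $Cr$. The claim follows because the flow is bi-Lipschitz.
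\end{proof}

\begin{proof}[Proof of the Main Theorem, part (c)]
Fix a small $r_0$, and let $r_{j+1}=r_j^{1+\e}$. By Lemma \ref{flat}, $Z$ is covered by $N_j\leq C^{j+1}r_j^{1-n}$ balls of radius $r_j$ centered in $Z$. Since $j=O(\log\log(1/r_j))$, for every $\delta>0$ and large $j$ we have
$$N_j\leq r_j^{1-n-\delta}.$$
So $\dim Z\leq n-1$. The set $\Sigma$ is a countable union of Lipschitz images of such sets $Z$, and hence $\dim\Sigma\leq n-1$.

By Lemma \ref{clean}, $T$ maps the part of $Z$ in each of these balls into an interval of length $Cr_j^\gamma$. Therefore $\dim T(Z)\leq(n-1+\delta)/\gamma$. Letting $\delta\to0$ and $\gamma\to2$ gives the bound on the singular times.

Finally let $n\geq3$, and let $N_j(t)$ be the number of these intervals that contain $t$. Then
$$\int N_j(t)\,dt\leq Cr_j^{\gamma+1-n-\delta}.$$
Given $\sigma>n-3$, choose $\gamma$ and $\delta$ with $\sigma+\gamma+1-n-\delta>0$. Then $\sum_jr_j^\sigma N_j(t)<\infty$ for almost every $t$. For such $t$, the set $Z\cap\{T=t\}$ is covered by $N_j(t)$ balls of radius $r_j$, so its $\sigma$-dimensional Hausdorff measure is zero. Letting $\sigma\downarrow n-3$ along a sequence, we obtain $\dim\Sigma_t\leq n-3$ for almost every $t$.
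\end{proof}

\begin{thebibliography}{CVW}
\small
\bibitem[AC]{AC} D. G. Aronson and L. A. Caffarelli, The initial trace of a solution of the porous medium equation, Trans. Amer. Math. Soc. 280 (1983), 351--366.
\bibitem[AG]{AG} D. G. Aronson and J. Graveleau, A selfsimilar solution to the focusing problem for the porous medium equation, European J. Appl. Math. 4 (1993), 65--81.
\bibitem[BCP]{BCP} Ph. B\'enilan, M. G. Crandall and M. Pierre, Solutions of the porous medium equation in $\R^N$ under optimal conditions on initial values, Indiana Univ. Math. J. 33 (1984), 51--87.
\bibitem[BH]{BH} M. Bertsch and D. Hilhorst, A density dependent diffusion equation in population dynamics: stabilization to equilibrium, SIAM J. Math. Anal. 17 (1986), 863--883.
\bibitem[C]{C} L. A. Caffarelli, The obstacle problem revisited, J. Fourier Anal. Appl. 4 (1998), 383--402.
\bibitem[CF]{CF} L. A. Caffarelli and A. Friedman, Regularity of the free boundary of a gas flow in an $n$-dimensional porous medium, Indiana Univ. Math. J. 29 (1980), 361--391.
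\bibitem[CKM]{CKM} C. Collins, I. Kim and S. Munoz, Space-time geometry of Hele-Shaw flow, arXiv:2608.16509.
\bibitem[CS]{CS} P. Cannarsa and C. Sinestrari, Semiconcave Functions, Hamilton--Jacobi Equations, and Optimal Control, Birkh\"auser, 2004.
\bibitem[CVW]{CVW} L. A. Caffarelli, J. L. V\'azquez and N. I. Wolanski, Lipschitz continuity of solutions and interfaces of the $N$-dimensional porous medium equation, Indiana Univ. Math. J. 36 (1987), 373--401.
\bibitem[CW]{CW} L. A. Caffarelli and N. I. Wolanski, $C^{1,\alpha}$ regularity of the free boundary for the $N$-dimensional porous media equation, Comm. Pure Appl. Math. 43 (1990), 885--902.
\bibitem[DH]{DH} P. Daskalopoulos and R. Hamilton, Regularity of the free boundary for the porous medium equation, J. Amer. Math. Soc. 11 (1998), 899--965.
\bibitem[DiB]{DiB} E. DiBenedetto, Intrinsic Harnack type inequalities for solutions of certain degenerate parabolic equations, Arch. Rational Mech. Anal. 100 (1988), 129--147.
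\bibitem[DS]{DS} D. De Silva and O. Savin, A short proof of boundary Harnack principle, J. Differential Equations 269 (2020), 2419--2429.
\bibitem[FRS1]{FRS1} A. Figalli, X. Ros-Oton and J. Serra, Generic regularity of free boundaries for the obstacle problem, Publ. Math. IH\'ES 132 (2020), 181--292.
\bibitem[FRS2]{FRS2} A. Figalli, X. Ros-Oton and J. Serra, The singular set in the Stefan problem, J. Amer. Math. Soc. 37 (2024), 305--389.
\bibitem[HZ]{HZ} S. Hwang and Y. P. Zhang, Continuity results for degenerate diffusion equations with $L^p_tL^q_x$ drifts, Nonlinear Anal. 211 (2021), 112413.
\bibitem[KKV]{KKV} C. Kienzler, H. Koch and J. L. V\'azquez, Flatness implies smoothness for solutions of the porous medium equation, Calc. Var. Partial Differential Equations 57 (2018), Paper 18.
\bibitem[KL]{KL} I. C. Kim and H. K. Lei, Degenerate diffusion with a drift potential: a viscosity solutions approach, Discrete Contin. Dyn. Syst. 27 (2010), 767--786.
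\bibitem[Ko]{Ko} H. Koch, Non-Euclidean singular integrals and the porous medium equation, Habilitation thesis, Heidelberg, 1999.
\bibitem[KZ1]{KZ1} I. Kim and Y. P. Zhang, Regularity properties of degenerate diffusion equations with drifts, SIAM J. Math. Anal. 50 (2018), 4371--4406.
\bibitem[KZ2]{KZ2} I. Kim and Y. P. Zhang, Porous medium equation with a drift: free boundary regularity, Arch. Ration. Mech. Anal. 242 (2021), 1177--1228.
\bibitem[LWZ]{LWZ} J. Liu, J. Wang and M. Zhou, Free boundary regularity for the porous medium equation, arXiv:2610.25740.
\bibitem[P]{P} M. Pierre, Uniqueness of the solutions of $u_t-\Delta\varphi(u)=0$ with initial datum a measure, Nonlinear Anal. 6 (1982), 175--187.
\bibitem[V]{V} J. L. V\'azquez, The Porous Medium Equation: Mathematical Theory, Oxford University Press, 2007.
\bibitem[Z]{Z} Y. P. Zhang, $C^1$-regularity of the free boundary for Hele-Shaw flow with source and drift, arXiv:2604.26906.
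\end{thebibliography}

\end{document}
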